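\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Classification of multi-solitons for NLS in 1d]{Classification and asymptotic stability of multi-solitons for the supercritical nonlinear Schr\"odinger equation in one dimension}
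\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the $L^2$-supercritical focusing Schr\"odinger equation on the line, we classify all solutions that approach, in $H^1$, a sum of $N$ solitons with distinct velocities. They form exactly the $N$-parameter family constructed by Combet. No rate of convergence, spatial decay, symmetry or lower bound on the relative velocities is assumed. We also prove that multi-solitons are asymptotically stable in the energy space, up to their $N$ unstable directions. Both results come from an almost conserved wave action, which shows that the solitons cannot absorb radiation.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

This paper concerns the long time behavior of solutions to
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\partial_x^2u+|u|^{p-1}u=0,\qquad (t,x)\in I\times\R,\quad p>5 .
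\end{equation}
Solutions are always taken in $C(I;H^1(\R))$. They conserve the mass $M(u)=\|u\|_{L^2}^2$ and the energy $E(u)=\frac12\|\partial_xu\|_{L^2}^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}$, and they can be continued as long as their $H^1$ norm stays bounded \cite{Caz03}.

Let $Q_\omega$ be the positive even solution in $H^1$ of $-Q''+\omega Q-Q^p=0$. For $\bs=(\omega,v,y,\gamma)\in(0,\infty)\times\R^3$ we put
\[
(\Gamma_{\bs}w)(x):=e^{i(\gamma+v(x-y))}w(x-y),\qquad R_{\bs}:=\Gamma_{\bs}Q_\omega .
\]
If $\omega'=v'=0$, $y'=2v$ and $\gamma'=\omega+v^2$, then $R_{\bs(t)}$ solves \eqref{NLS}. This is the soliton with velocity $2v$. It is unstable: the linearized equation has real eigenvalues $\pm e_\omega$, with eigenfunctions $Y_\omega^\pm$.

The description of the dynamics at the ground state level, due to Duyckaerts and Roudenko \cite{DuRo10} and to Campos, Farah, and Roudenko \cite{CFR22}, rests on a classification of the solutions that converge to one soliton. For odd solutions the first critical level is that of two solitons,
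\begin{equation}\label{threshold}
E(u)M(u)^\sigma=2^{1+\sigma}E(Q_1)M(Q_1)^\sigma,\qquad \sigma=\tfrac{p+3}{p-5}.
\end{equation}
Inui \cite{Inu17} treated odd solutions below this level. Gustafson and Inui \cite{GuIn22} proved that on it they scatter or blow up, assuming finite variance for the blow-up. Arbitrarily close above \eqref{threshold} this dichotomy fails, because of solutions that converge to a sum of solitons. Such \emph{multi-solitons} are the model non-radiating states in the soliton resolution conjecture (see \cite{Tao07}), and to go further one has to know all of them.

Multi-solitons were constructed by Merle \cite{Mer90} in the $L^2$-critical case, by Martel and Merle \cite{MaMe06} in the subcritical case, and by C\^ote, Martel, and Merle \cite{CMM11} in the supercritical case. For \eqref{NLS}, Combet found an $N$-parameter family.

\begin{theorem*}[{\cite{CMM11}, \cite[Section 3]{Com14}}]
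Let $R_j(t)=\Gamma_j(t)Q_{\omega_j}$, $1\le j\le N$, be solitons with distinct velocities, labeled so that the numbers $e_j:=e_{\omega_j}$ are nondecreasing. For $0\le j\le N$ and $A_1,\dots,A_j\in\R$ there is a solution $\Phi_{A_1,\dots,A_j}$, defined for large $t$, that converges exponentially to $\sum_kR_k(t)$ in $H^1$. For $j\geq1$,
\begin{equation}\label{combet}
\Phi_{A_1,\dots,A_j}(t)-\Phi_{A_1,\dots,A_{j-1}}(t)=A_je^{-e_jt}\Gamma_j(t)Y_{\omega_j}^-+o_{H^1}(e^{-e_jt}).
\end{equation}
The solutions $\Phi_A$, $A\in\R^N$, are pairwise distinct.
\end{theorem*}

Whether there are other multi-solitons is left open in \cite{Com14}. For the generalized KdV equation the classification was obtained by Martel \cite{Mar05} and Combet \cite{Com11}, using monotonicity formulas that have no analogue for \eqref{NLS}. For Klein--Gordon equations it is due to Chen and Jendrej \cite{ChJe24}. For non-integrable Schr\"odinger equations, uniqueness of multi-solitons is a well-known problem (see \cite{Mar18}). The results we know of, by C\^ote and Friederich \cite{CoFr21} and by Cao, Su, and Zhang \cite{CSZ23}, concern stable or critical solitons and assume a polynomial rate of convergence.

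The known stability results are also restricted. Martel, Merle, and Tsai \cite{MMT06} proved orbital stability in $H^1$ for sums of stable solitons, under a lower bound on the relative velocities. Asymptotic stability was obtained for spatially localized perturbations by Perelman \cite{Per97}, by Rodnianski, Schlag, and Soffer \cite{RSS03}, and, for \eqref{NLS} on a set of finite codimension, by Chen and Moutinho \cite{ChMo25}. The last work extends the one-soliton theorem of Krieger and Schlag \cite{KrSc06}.

\subsection{Main results}

Fix $N\ge1$, frequencies $\omega_1^0,\dots,\omega_N^0>0$, and any $v_1^0<\dots<v_N^0$. Let $\cU(\alpha,D)$ be the set of $g\in H^1(\R)$ such that
\begin{equation}\label{tube}
\Big\|g-\sum_{j=1}^NR_{(\omega_j^0,v_j^0,y_j,\gamma_j)}\Big\|_{H^1}<\alpha
\quad\text{for some $\gamma_j,y_j$ with $y_{j+1}-y_j>D$.}
\end{equation}

\begin{theorem}[Classification]\label{thm1}
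Let $u$ be a solution to \eqref{NLS}, defined for large $t$, such that $u(t)\in\cU(\alpha(t),D(t))$ with $\alpha(t)\to0$ and $D(t)\to\infty$ as $t\to\infty$. Then there are solitons $R_j(t)$ with parameters $(\omega_j^0,v_j^0)$ such that $u(t)-\sum_jR_j(t)\to0$ exponentially in $H^1$. Moreover, $u=\Phi_A$ for a unique $A\in\R^N$.
\end{theorem}

In particular, for given solitons with distinct velocities, the $\Phi_A$ are the only solutions with $\|u(t)-\sum_jR_j(t)\|_{H^1}\to0$. The following consequence describes the odd two-solitons above \eqref{threshold}.

\begin{corollary}\label{cor1}
Let $R$ be a soliton with nonzero velocity. The odd solutions with $\|u(t,x)-R(t,x)+R(t,-x)\|_{H^1_x}\to0$ as $t\to\infty$ are the $\Phi_A$ with $A$ on a certain line in $\R^2$.
\end{corollary}

Our second theorem allows radiation.

\begin{theorem}[Asymptotic stability]\label{thm2}
There are $\delta_0,D_0,C,c>0$ with the following properties.
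\begin{enumerate}
\item Let $u$ be a solution with $u(t)\in\cU(\delta_0,D_0)$ for all $t\ge0$. Then there are $C^1$ parameters $\bs_j(t)=(\omega_j,v_j,y_j,\gamma_j)(t)$ such that
\[
\lim_{t\to\infty}\Big\|u(t)-\sum_{j=1}^NR_{\bs_j(t)}\Big\|_{L^\infty(\R)}=0
\]
and $\omega_j'$, $v_j'$, $y_j'-2v_j$, $\gamma_j'-\omega_j-v_j^2$ belong to $L^1(0,\infty)$. If moreover $u(0)\in\cU(\alpha,D)$ with $\alpha\le\delta_0$ and $D\ge D_0$, then $u(t)\in\cU(C(\alpha+e^{-cD}),D-1)$ for all $t\geq 0$.
\item Let $g$ satisfy \eqref{tube} with $\alpha$ small and $D$ large enough. Then there is $b\in\R^N$ with $|b|\le C(\alpha+e^{-cD})$ such that the solution with data
\[
g+\sum_{j=1}^Nb_j\Gamma_{(\omega_j^0,v_j^0,y_j,\gamma_j)}Y^+_{\omega_j^0}
\]
exists and stays in $\cU(\delta_0,D_0)$ for all $t\ge0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Both theorems hold for every $p>5$, with no unverified spectral hypothesis. We use the fact, proved in \cite{KrSc06}, that the linearized operator has no internal mode and no threshold resonance. Our proof does not cover $p\le5$ or higher dimensions.
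\end{remark}

\begin{remark}
The velocities must be distinct. With equal velocities there are multi-solitons of another kind, with logarithmic separation \cite{Ngu19}, and we do not classify them. In Theorem \ref{thm2} we do not claim that the remainder is asymptotic to a free wave in $H^1$.
\end{remark}

\subsection{Idea of proof}

Write $u=\sum_jR_{\bs_j(t)}+\eps$. The usual localized energy of $\eps$ has a time derivative of size $t^{-1}\|\eps\|_{H^1}^2$. This is why a rate of convergence has been needed. The term reflects a real effect, since a wave that bounces between two receding solitons loses energy at each reflection.

What such a wave does not lose is its action, the number of quanta it carries. In Section \ref{sec3} we show that the linearized flow conserves a positive quadratic form which differs from $\|\eps\|_{L^2}^2$ by an exponentially localized term. The $L^2$ norm is Galilean invariant, so these forms can be glued for solitons with any velocities and frequencies, and no term of size $t^{-1}$ appears. A related localization property of spectral projections was used for one soliton by Buslaev and Perelman \cite{BuPe95}.

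The remaining error is cubic and located near the solitons. To integrate it in time we prove a local decay estimate in Section \ref{sec5}. It combines a virial inequality in the style of Kowalczyk, Martel, and Mu\~noz \cite{KMM22} with linear dispersion, as Cuccagna and Maeda \cite{CuMa25} did for one soliton. With several solitons, reflections destroy the monotonicity of the virial. We restore it by making the weight at each soliton proportional to its velocity, so that the loss is cancelled by the energy. This is related to the functional of \cite{MMT06}. The condition on the relative velocities in that paper is avoided because the action controls the exchange of mass.

Finally, an interaction Morawetz estimate \cite{CGT09,PlVe09} shows that the energy in high frequencies is almost constant. The outcome is Proposition \ref{key}: up to the hyperbolic modes and the interaction of the solitons, $\|\eps(t)\|_{H^1}$ has the same size at all times. Used forward in time this gives stability. Used backward from $t=\infty$ it gives the classification.

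\subsection{Notation}

We regard $\mathbb C$ as $\R^2$, with $a\cdot b=\re(a\bar b)$ and $\langle g,h\rangle=\int g\cdot h\,dx$. Operators are real-linear. We set $F(z)=|z|^{p+1}/(p+1)$ and $f(z)=\nabla F(z)=|z|^{p-1}z$, and $f',f''$ are the real differentials of $f$. We write $\|\cdot\|_q$ for the $L^q$ norm and $\jx=(1+x^2)^{1/2}$.

Constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $p$ and $(\omega_j^0,v_j^0)_j$. Further dependence is shown by a subscript. The constant $c>0$ may be decreased from line to line.

\section{Preliminaries}

The linearization of \eqref{NLS} around a soliton, in its own frame, is $\partial_tw=\cL_\omega w$, where
\[
L_\omega:=-\partial_x^2+\omega-f'(Q_\omega),\qquad \cL_\omega:=-iL_\omega .
\]
We often drop the index $\omega$. The following facts are known.

\begin{lemma}[{\cite{Wei85}, \cite[Sections 7--9]{KrSc06}}]\label{spec}
Let $p>5$ and $\omega>0$.
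\begin{enumerate}
\item The operator $L$ has exactly one negative eigenvalue, and its kernel is $\Span\{iQ,\partial_xQ\}$.
\item The generalized kernel of $\cL$ is $\cN_\omega=\Span\{iQ,\partial_xQ,\partial_\omega Q,ixQ\}$, and $\cL^2=0$ on it. The only other eigenvalues are $\pm e_\omega$. They are simple, and the eigenfunctions $Y^\pm$ are even, smooth and exponentially decaying.
\item The form $\langle i\,\cdot,\cdot\rangle$ is nondegenerate on $\cN_\omega$ and on $\Span\{Y^\pm\}$. The spectral projection
\[
P_dw=P_0w+a^+(w)Y^++a^-(w)Y^-,\qquad P_0w\in\cN_\omega,
\]
is the orthogonal projection for this form.
\item With $P_c=1-P_d$,
\[
\|e^{t\cL}P_cg\|_\infty\lesssim|t|^{-1/2}\|g\|_1,\qquad
\|\jx^{-1}e^{t\cL}P_cg\|_\infty\lesssim|t|^{-3/2}\|\jx g\|_1 .
\]
\end{enumerate}
\end{lemma}

Interpolation in (4) gives
\begin{equation}\label{disp}
\|\jx^{-5/8}e^{t\cL}P_cg\|_\infty\lesssim\min(|t|^{-1/2},|t|^{-9/8})\,\|\jx^{5/8}g\|_1 .
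\end{equation}
We also have the standard coercivity
\begin{equation}\label{coer}
\langle LP_cw,P_cw\rangle\gtrsim\|P_cw\|_{H^1}^2 .
\end{equation}
Indeed, $\langle LY^\pm,Y^\pm\rangle=0$ and $\langle LY^+,Y^-\rangle\ne0$, so $\Span\{Y^\pm\}$ contains a negative direction of $L$. Hence $L\ge0$ on the $L$-orthogonal complement of this plane, and there the form vanishes only on $\ker L\subset\cN_\omega$. That complement contains the range of $P_c$, and \eqref{coer} follows by weak compactness.

Fix $\kappa\in(0,1)$ so small that, for $\omega$ near any $\omega_j^0$, we have $10\kappa<\sqrt\omega$ and the elements of the range of $P_d$ are $O(e^{-10\kappa|x|})$ together with their derivatives. We use the local norm
\[
\|w\|_0:=\|e^{-\kappa\jx}w\|_2 .
\]

\section{The wave action}\label{sec3}

\begin{proposition}\label{action}
There is a symmetric operator $B=B_\omega$ such that
\begin{align}
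\|e^{2\kappa\jx}Bw\|_{H^1}&\lesssim\|w\|_0,\label{B1}\\
\|w\|_2^2+\langle Bw,w\rangle&\approx\|P_cw\|_2^2,\label{B2}\\
\langle Bw,\cL w\rangle&=-\langle if'(Q)w,w\rangle\qquad(w\in H^1).\label{B3}
\end{align}
\end{proposition}

\begin{proof}
Let $\tilde L:=P_c^*LP_c+P_d^*P_d$. By \eqref{coer}, $\langle\tilde Lw,w\rangle\approx\|w\|_{H^1}^2$. We have $\tilde L=L_0+U$, where $L_0=-\partial_x^2+\omega$ and $U$ is the sum of $-f'(Q)$ and an operator of finite rank. The operator $U$ is symmetric and maps $e^{2\kappa\jx}L^2$ into $e^{-2\kappa\jx}L^2$. Since $P_c^*i=iP_c$,
\[
\tilde\cL:=-i\tilde L=P_c\cL P_c-P_d\,i\,P_d .
\]
Therefore $P_ce^{t\cL}=e^{t\tilde\cL}P_c$.

For $\lambda\in\R$ let $T_\lambda=\tilde L+i\lambda$ and $T^0_\lambda=L_0+i\lambda$. Since $\langle iw,w\rangle=0$, the Lax--Milgram lemma shows that their inverses map $H^{-1}$ to $H^1$ with norm bounded uniformly in $\lambda$. Define
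\[
\mathfrak a(w):=\frac1\pi\int_\R\langle T_\lambda^{-1}iw,iw\rangle\,d\lambda
=\frac1\pi\int_\R\langle\tilde Lh_\lambda,h_\lambda\rangle\,d\lambda,\qquad h_\lambda:=T_\lambda^{-1}iw .
\]
With $L_0$ and $h_\lambda^0=(T^0_\lambda)^{-1}iw$ in place of $\tilde L$ and $h_\lambda$, this expression equals $\|w\|_2^2$ by Plancherel's theorem. The identities
\[
h_\lambda-h_\lambda^0=-T_\lambda^{-1}Uh_\lambda^0=-(T_\lambda^0)^{-1}Uh_\lambda
\]
give $\|h_\lambda\|_{H^1}\approx\|h^0_\lambda\|_{H^1}$. Thus $\mathfrak a(w)\approx\|w\|_2^2$. Moreover $h_\lambda=(\lambda+\tilde\cL)^{-1}w$. The group $e^{t\tilde\cL}$ commutes with this resolvent and preserves $\langle\tilde L\,\cdot,\cdot\rangle$, so it preserves $\mathfrak a$.

Next we use
\[
T_\lambda^{-1}-(T^0_\lambda)^{-1}=-(T^0_\lambda)^{-1}\big(U-UT_\lambda^{-1}U\big)(T^0_\lambda)^{-1}.
\]
The operator $(T_\lambda^0)^{-1}$ is the convolution with $e^{-\sqrt{\omega+i\lambda}\,|x|}/(2\sqrt{\omega+i\lambda})$. With any weight $e^{\beta\jx}$, $|\beta|\le2\kappa$, it has norm $O(\langle\lambda\rangle^{-1})$ on $L^2$ and $O(\langle\lambda\rangle^{-1/2})$ from $L^2$ to $H^1$. The right-hand side therefore satisfies \eqref{B1} with constant $O(\langle\lambda\rangle^{-3/2})$. Its adjoint is obtained by changing $\lambda$ to $-\lambda$. Integrating in $\lambda$, we get $\mathfrak a(w)=\|w\|_2^2+\langle B_0w,w\rangle$ with $B_0$ symmetric and satisfying \eqref{B1}.

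Set $B:=P_c^*(1+B_0)P_c-1$. Then \eqref{B1} holds, and $\|w\|_2^2+\langle Bw,w\rangle=\mathfrak a(P_cw)$, which gives \eqref{B2}. This quantity is conserved by $e^{t\cL}$. Differentiating at $t=0$ and using $\langle\cL w,w\rangle=\langle if'(Q)w,w\rangle$, we obtain \eqref{B3} for $w\in H^2$, and then for $w\in H^1$ by density.
\end{proof}

We write $\cL_j$, $B_j$, $P_{d,j}$, $P_{c,j}$, $P_{0,j}$, $a_j^\pm$, $e_j$ for the objects associated with $\omega_j^0$. Given parameters $\bs_1,\dots,\bs_N$ and $g\in L^2$, the \emph{wave action} of $g$ is
\[
\cA(g):=\|g\|_2^2+\sum_{j=1}^N\langle B_jg_j,g_j\rangle,\qquad g_j:=\Gamma_{\bs_j}^{-1}g .
\]

\begin{corollary}\label{actcoer}
If $\min_{j\neq k}|y_j-y_k|$ is large enough, then
\[
|\cA(g)|\lesssim\|g\|_2^2,\qquad \|g\|_2^2\le C\cA(g)+C\sum_j\|P_{d,j}g_j\|_2^2 .
\]
\end{corollary}

\begin{proof}
The first bound follows from \eqref{B1}. Let $\tilde g_j$ be the restriction of $g_j$ to the points $x$ for which $x+y_j$ is closer to $y_j$ than to any other $y_k$. Then $\|g\|_2^2=\sum_j\|\tilde g_j\|_2^2$, and $\|g_j-\tilde g_j\|_0=o(1)\|g\|_2$ as the separation tends to infinity. By \eqref{B1} and \eqref{B2},
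\[
\cA(g)\ge c\sum_j\|P_{c,j}\tilde g_j\|_2^2-o(1)\|g\|_2^2 .
\]
Since $\|P_{d,j}(g_j-\tilde g_j)\|_2=o(1)\|g\|_2$, the second bound follows.
\end{proof}

\section{Modulation}\label{sec4}

In Sections \ref{sec4}--\ref{sec6}, $u$ is a solution on $[0,T)$, $T\le\infty$, such that
\begin{equation}\label{hyp}
u(t)\in\cU(\delta,D_0)\quad(0\le t<T),\qquad u(0)\in\cU(\delta,D),
\end{equation}
where $\delta\le\delta_0$ and $D\ge D_0$. The constants $\delta_0$ and $1/D_0$ are small and will be decreased finitely many times. Interactions between different solitons are measured by
\[
\vartheta(t):=e^{-c(D+t)} .
\]

\subsection{Estimate of the parameters}

\begin{lemma}[Modulation]\label{mod}
There are $C^1$ parameters $\bs_j(t)$ such that, with
\[
R_j=R_{\bs_j},\quad R=\sum_jR_j,\quad\eps=u-R,\quad w_j=\Gamma_{\bs_j}^{-1}\eps,\quad Z=\sum_j\|w_j\|_0^2,
\]
we have $\langle w_j,i\xi\rangle=0$ for all $\xi\in\cN_{\omega_j(t)}$, and
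\begin{gather}
\|\eps\|_{H^1}+|\omega_j-\omega_j^0|+|v_j-v_j^0|\lesssim\delta,\qquad y_{j+1}-y_j> D-1+ct,\label{small}\\
m:=\sum_j\big(|\omega_j'|+|v_j'|+|y_j'-2v_j|+|\gamma_j'-\omega_j-v_j^2|\big)\lesssim Z+\vartheta .\label{m}
\end{gather}
At a time when $u(t)\in\cU(\alpha,D_0)$, the first bound in \eqref{small} holds with $\alpha$ in place of $\delta$.
\end{lemma}

\begin{proof}
The decomposition, its local uniqueness and the first bound come from the implicit function theorem. The relevant matrix is close to a block diagonal one, whose blocks are those of $\langle i\,\cdot,\cdot\rangle$ on the spaces $\cN_{\omega_j}$. The parameters are $C^1$ because $u\in C^1([0,T);H^{-1})$.

A computation gives
\begin{equation}\label{Rt}
\partial_tR_j=i(\omega_j+v_j^2)R_j-2v_j\partial_xR_j+\Gamma_{\bs_j}\xi_j,
\end{equation}
where, with $Q=Q_{\omega_j}$,
\[
\xi_j=\omega_j'\partial_\omega Q+v_j'\,ixQ-(y_j'-2v_j)\partial_xQ+\big(\gamma_j'-\omega_j-v_j^2-v_j(y_j'-2v_j)\big)iQ .
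\]
Thus $\xi_j\in\cN_{\omega_j}$ and $\sum_j\|\xi_j\|_2\approx m$. With $n:=f(R+\eps)-f(R)$, the remainder solves
\begin{equation}\label{eqeps}
i\partial_t\eps+\partial_x^2\eps+n=\cE,\qquad\cE:=-i\sum_j\Gamma_{\bs_j}\xi_j+\sum_jf(R_j)-f(R).
\end{equation}
In the frame of the $j$-th soliton this reads
\begin{equation}\label{eqw0}
\partial_tw_j=\cL_{\omega_j}w_j-\xi_j+O\big(m(\jx|w_j|+|\partial_xw_j|)+|w_j|^2\big)+\iota_j .
\end{equation}
Here $\iota_j$ collects the terms containing a factor $R_k$ or $\xi_k$ with $k\neq j$. It satisfies $\|\iota_j\|_0\lesssim(1+m)e^{-c\min_{k\ne j}|y_k-y_j|}$.

Now differentiate the orthogonality conditions. The linear term drops out, because
\[
\langle\cL_{\omega_j}w_j,i\xi\rangle=-\langle w_j,i\cL_{\omega_j}\xi\rangle=0\qquad(\xi\in\cN_{\omega_j}).
\]
We obtain $m\lesssim Z+e^{-c\min_{k\neq j}|y_k-y_j|}$. In particular $y_j'$ is close to $2v_j^0$. This gives the second bound in \eqref{small}, and then \eqref{m}.
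\end{proof}

Note that $Z\lesssim\delta Z^{1/2}$ and $\|\cE\|_{H^1}\lesssim Z+\vartheta$. Replacing $\omega_j$ by $\omega_j^0$ in \eqref{eqw0}, we get
\begin{equation}\label{eqw}
\partial_tw_j=\cL_jw_j+F_j,\qquad\|e^{-2\kappa\jx}F_j\|_2\lesssim\delta Z^{1/2}+\vartheta .
\end{equation}
We write $a_j^\pm(t)=a_j^\pm(w_j(t))$ and $a^\pm=(a_j^\pm)_j$. By \eqref{eqw} and the orthogonality conditions,
\begin{equation}\label{eqa}
(a_j^\pm)'=\pm e_ja_j^\pm+O(\delta Z^{1/2}+\vartheta),\qquad\|P_{0,j}w_j\|_2\lesssim\delta Z^{1/2}.
\end{equation}

\subsection{Almost conservation laws}

We set
\begin{gather*}
\rho=|\eps|^2,\qquad J=\im(\bar\eps\,\partial_x\eps),\qquad\cP=F(R+\eps)-F(R)-f(R)\cdot\eps,\\
n_2=n-f'(R)\eps,\qquad H=\int(|\partial_x\eps|^2-2\cP)\,dx .
\end{gather*}
Then $n$ and $n_2$ are the gradients of $\cP$ with respect to $\eps$ and $R$, and
\begin{equation}\label{ptwise}
|n_2|\lesssim\rho,\qquad|\cP|+|n\cdot\eps|\lesssim|R|^{p-1}\rho+|\eps|^{p+1}.
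\end{equation}
Phase invariance of $\cP$ gives $n\cdot i\eps+n_2\cdot iR=0$. Also $\partial_x\cP=n\cdot\partial_x\eps+n_2\cdot\partial_xR$. Hence \eqref{eqeps} yields, in the sense of distributions,
\begin{align}
\partial_t\rho&=-2\partial_xJ+2n_2\cdot iR-2\eps\cdot i\cE,\label{rho}\\
\partial_tJ&=-\partial_x\big(2|\partial_x\eps|^2-\tfrac12\partial_x^2\rho+2\cP-n\cdot\eps\big)
+2n_2\cdot\partial_xR+\cE\cdot\partial_x\eps-\partial_x\cE\cdot\eps .\label{J}
\end{align}
The mass and the momentum that the $j$-th soliton passes to $\eps$ per unit time are
\[
q_j:=2\langle n_2,iR_j\rangle,\qquad r_j:=2\langle n_2,\partial_xR_j\rangle,\qquad |q_j|+|r_j|\lesssim Z .
\]
The key point of the next lemma is that $q_j$ is, to leading order, a time derivative.

\begin{lemma}\label{laws}
Let $V=\sum_jf'(R_j)$. Up to errors $O(\delta Z+\vartheta)$, we have
\begin{gather}
\frac d{dt}\langle B_jw_j,w_j\rangle=-q_j,\qquad\frac d{dt}\cA(\eps)=0,\label{dB}\\
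H'=\sum_j\big(2v_j^0r_j-(\omega_j^0+(v_j^0)^2)q_j\big)=-\langle(\partial_tV)\eps,\eps\rangle .\label{dH}
\end{gather}
\end{lemma}

\begin{proof}
We have $n_2=\frac12f''(R_j)(\eps,\eps)+O(|\eps|^3+\rho\sum_{k\ne j}|R_k|)$. Differentiating $f'(e^{i\tau}Q)e^{i\tau}w=e^{i\tau}f'(Q)w$ at $\tau=0$ gives
\[
\langle f''(Q)(w,w),iQ\rangle=2\langle if'(Q)w,w\rangle .
\]
Thus $q_j=2\langle if'(Q_{\omega_j^0})w_j,w_j\rangle+O(\delta Z+\vartheta)$. The first identity in \eqref{dB} now follows from \eqref{eqw}, \eqref{B1} and \eqref{B3}. The second follows from the first and \eqref{rho}.

Since $H=2E(u)-2E(R)-2\langle E'(R),\eps\rangle$ and $E(u)$ is constant, $H$ is $C^1$. From \eqref{eqeps},
\[
H'=-2\langle n_2,\partial_tR\rangle+2\langle\partial_x^2\eps+n,i\cE\rangle .
\]
The last term is $O(\delta\|\cE\|_{H^1})$. Inserting \eqref{Rt} gives the first expression in \eqref{dH}. Inserting the expansion of $n_2$ gives the second.
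\end{proof}

\section{Decay of the remainder}\label{sec5}

Throughout this section $I=[T_1,T_2]\subset[0,T)$ and
\[
\eta:=\sup_{t\in I}\|\eps(t)\|_{H^1},\qquad\vartheta_1:=\vartheta(T_1).
\]

\subsection{A virial inequality for several solitons}

Let $\ell$ be a large parameter and $\Lambda=\ell^{3/2}$. The rate $c$ in $\vartheta$ may depend on $\ell$. Put $v_0^0=v_1^0-1$ and $v_{N+1}^0=v_N^0+1$. Take a smooth nondecreasing function $h$ on $[0,\infty)$ with $h=0$ on $[0,1]$ and $h(x)=x$ for $x\ge2$. Define
\[
\zeta_j(x):=\jx^{1/4}e^{-\nu_j^\pm h(|x|)}\quad(\pm x\ge0),\qquad\varphi_j(x):=\int_0^x\zeta_j^2 .
\]
By continuity we can choose $\nu_j^\pm\approx1/\ell$ so that
\begin{equation}\label{match}
\varphi_j(+\infty)=\Lambda(v_{j+1}^0-v_j^0),\qquad\varphi_j(-\infty)=-\Lambda(v_j^0-v_{j-1}^0).
\end{equation}
Let
\[
X^2:=\sum_j\big(\|\partial_x(\zeta_jw_j)\|_2^2+\|\jx^{-1}\zeta_jw_j\|_2^2\big).
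\]
Uniformly in large $\ell$ we have
\begin{equation}\label{XZ}
\|e^{-\kappa\jx/2}w_j\|_{H^1}\lesssim X,\qquad Z\lesssim X^2 .
\end{equation}

\begin{lemma}\label{virial}
With $C$ independent of $\ell$,
\[
\int_IX^2dt\le C\int_IZ\,dt+C_\ell\Big(\delta\int_IX^2dt+\eta^2+\vartheta_1\Big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal I=\int(\varphi J+\psi\rho)\,dx$, where
\[
\varphi=\Lambda(v_1^0+v_N^0)+\sum_j\varphi_j(x-y_j(t)),\qquad\psi=-\sum_jv_j(t)\varphi_j(x-y_j(t)).
\]
We use \eqref{rho}, \eqref{J}, \eqref{m} and the identity
\[
|\partial_x\eps|^2-2v_jJ+v_j^2\rho=|\partial_xw_j|^2(x-y_j).
\]
They give $\mathcal I'=\mathcal I_1+\mathcal I_2+\mathcal I_3+O_\ell(\delta Z+\vartheta)$, where
\begin{gather*}
\mathcal I_1=\sum_j\int\big(2\zeta_j^2|\partial_xw_j|^2-\tfrac12(\zeta_j^2)''|w_j|^2\big)dx,\qquad
\mathcal I_2=\int\partial_x\varphi\,(2\cP-n\cdot\eps)\,dx,\\
\mathcal I_3=2\int n_2\cdot(\varphi\,\partial_xR+\psi\,iR)\,dx .
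\end{gather*}

\emph{The term $\mathcal I_1$.} With $g=\zeta_jw_j$, the $j$-th summand equals $\int(2|\partial_xg|^2+(\log\zeta_j)''|g|^2)\,dx$. We have $(\log\zeta_j)''\ge-\frac14\jx^{-2}$ for $|x|\geq2$, and $(\log\zeta_j)''$ is bounded. Hardy's inequality on each half-line, applied after cutting $g$ off near the origin, gives
\[
\|\jx^{-1}g\|_2^2\le5\|\partial_xg\|_2^2+C\|g\|_{L^2(-2,2)}^2 .
\]
Hence $\mathcal I_1\ge c_1X^2-CZ$, with $c_1>0$ and $C$ independent of $\ell$.

\emph{The term $\mathcal I_2$.} The function $\zeta_j$ is decreasing for $x\ge C\ell$. For such $x$,
\[
\zeta_j|w_j|^2(x)=-\int_x^\infty\partial_x\big(|g|^2/\zeta_j\big)\le2\|w_j\|_2\|\partial_xg\|_2\lesssim\delta X .
\]
The same holds for $x\le-C\ell$. For $|x|\le C\ell$ the Sobolev inequality gives $\zeta_j|w_j|^2\lesssim_\ell\delta X$. Since $p>5$, it follows that
\[
\int\zeta_j^2|w_j|^{p+1}\lesssim\|\zeta_j|w_j|^2\|_\infty^2\|w_j\|_2^2\lesssim_\ell\delta X^2 .
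\]
By \eqref{ptwise} and $\zeta_j^2\le\jx^{1/2}$, we get $|\mathcal I_2|\le CZ+C_\ell(\delta X^2+\vartheta)$.

\emph{The term $\mathcal I_3$.} Suppose that $|x-y_k|$ is less than half the minimal separation. By \eqref{match}, there is a constant $\beta_k=O(\Lambda)$ such that
\[
\varphi=2\Lambda v_k^0+\varphi_k(x-y_k)+O_\ell(\vartheta),\qquad
\psi=\beta_k-v_k\varphi_k(x-y_k)+O_\ell(\delta+\vartheta).
\]
For other $x$, both $R_k$ and $\partial_xR_k$ are $O(\vartheta)$. Since $|\varphi_k(x)|\le\jx^{3/2}$,
\[
\mathcal I_3=\sum_k(2\Lambda v_k^0r_k+\beta_kq_k)+O(Z)+O_\ell(\delta Z+\vartheta).
\]
The sum is of size $\Lambda Z$, which is too large, but Lemma \ref{laws} removes it. Indeed, set
\[
\mathcal V:=\mathcal I-\Lambda H+\sum_k\big(\beta_k+\Lambda(\omega_k^0+(v_k^0)^2)\big)\langle B_kw_k,w_k\rangle .
\]
All terms in $r_k$ and $q_k$ cancel in $\mathcal V'$, so that
\[
\mathcal V'\ge c_1X^2-CZ-C_\ell(\delta X^2+\vartheta).
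\]
We integrate over $I$ and use $|\mathcal V|\lesssim_\ell\eta^2$.
\end{proof}

\subsection{Local decay}

\begin{lemma}\label{smooth}
With $C$ independent of $\ell$,
\[
\int_IZ\,dt\le(C\ell^{-1/4}+C_\ell\delta)\int_IX^2dt+C_\ell(\eta^2+\vartheta_1).
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function of $x/\ell$ that equals $1$ for $|x|\le\ell$ and vanishes for $|x|\ge2\ell$. By \eqref{eqw}, $g=\chi w_j$ solves
\[
\partial_tg=\cL_jg+S,\qquad S=\chi F_j-i(2\chi'\partial_xw_j+\chi''w_j).
\]
On $\ell\le|x|\le2\ell$ we have $\zeta_j\approx\ell^{1/4}$ and $|\zeta_j'|\lesssim\zeta_j/\ell$. So the $L^2$ norm of $|\partial_xw_j|+\ell^{-1}|w_j|$ on this set is $O(\ell^{-1/4}X)$. As $\frac58-1+\frac12-\frac14=-\frac18$,
\[
\|\jx^{5/8}S\|_1\le C\ell^{-1/8}X+C_\ell(\delta X+\vartheta).
\]
We apply Duhamel's formula from time $T_1$. The kernel in \eqref{disp} is integrable in time, so Young's inequality controls the contribution of $S$. For the initial data we use \eqref{disp} when $t\ge T_1+1$, and the boundedness of $e^{(t-T_1)\cL_j}$ on $L^2$ otherwise. We obtain
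\[
\int_I\|P_{c,j}g\|_0^2\,dt\le(C\ell^{-1/4}+C_\ell\delta)\int_IX^2dt+C_\ell(\eta^2+\vartheta_1).
\]
Next we integrate \eqref{eqa} forward from $T_1$ for $a_j^-$ and backward from $T_2$ for $a_j^+$. This gives
\[
\int_I\|P_{d,j}w_j\|_2^2\,dt\lesssim\delta^2\int_IZ\,dt+C_\ell(\eta^2+\vartheta_1).
\]
Finally, $w_j=P_{c,j}g+P_{d,j}w_j+P_{c,j}(1-\chi)w_j$. By \eqref{XZ}, the last term is $O(e^{-\kappa\ell/2}X)$ in the norm $\|\cdot\|_0$.
\end{proof}

\begin{proposition}\label{decay}
For a suitable fixed $\ell$ and small $\delta_0$,
\begin{equation}\label{dec}
\int_I(X^2+m)\,dt\lesssim\eta^2+\vartheta_1,\qquad
\int_I\|\partial_x\rho\|_2^2\,dt\lesssim\delta^2(\eta^2+\vartheta_1).
\end{equation}
\end{proposition}

\begin{proof}
Insert Lemma \ref{smooth} into Lemma \ref{virial}, and choose first $\ell$ large and then $\delta_0$ small. Together with \eqref{m}, this proves the first estimate. From now on $\ell$ is fixed.

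For the second, let
\[
\mathcal M=\iint\sgn(x-x')J(x)\rho(x')\,dx\,dx',\qquad |\mathcal M|\lesssim\delta^2\eta^2 .
\]
The terms in \eqref{rho} and \eqref{J} that are not in divergence form are $O(Z+\vartheta)$ in $L^1$. Using $\rho|\partial_x\eps|^2=J^2+\frac14(\partial_x\rho)^2$, we find
\[
\mathcal M'=2\|\partial_x\rho\|_2^2+2\int\rho\,(2\cP-n\cdot\eps)\,dx+O\big(\delta^2(Z+\vartheta)\big).
\]
This is justified by mollifying $\sgn$, since $\rho\in H^1$ and $J\in L^1\cap L^2$. The Gagliardo--Nirenberg inequality gives
\begin{equation}\label{GN}
\|\eps\|_\infty^6\lesssim\|\rho\|_1\|\partial_x\rho\|_2^2,\qquad
\|\eps\|_8^8\lesssim\|\rho\|_1^2\|\partial_x\rho\|_2^2 .
\end{equation}
By \eqref{ptwise} and $p+3>8$, the integral in $\mathcal M'$ is $O(\delta^2Z+\delta^4\|\partial_x\rho\|_2^2)$. Integration over $I$ completes the proof.
\end{proof}

\section{Radiation is not absorbed}\label{sec6}

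\begin{proposition}\label{key}
Let $I=[T_1,T_2]\subset[0,T)$, or $I=[T_1,\infty)$ if $T=\infty$. Then
\begin{equation}\label{star}
\sup_I\|\eps\|_{H^1}^2\lesssim\inf_I\|\eps\|_{H^1}^2+|a^-(T_1)|^2+|a^+(T_2)|^2+\vartheta(T_1),
\end{equation}
where the term $|a^+(T_2)|^2$ is absent if $I$ is unbounded.
\end{proposition}

\begin{proof}
Define $\eta$ and $\vartheta_1$ as before. The bounds \eqref{dec} extend to unbounded $I$ by monotone convergence. Fix $t_0\in I$, and let $\Theta$ be the right-hand side of \eqref{star} with $\|\eps(t_0)\|_{H^1}^2$ in place of the infimum.

\textbf{Step 1.} We estimate the $L^2$ norm. Integrating \eqref{eqa} as in Lemma \ref{smooth}, we get $\|P_{d,j}w_j(t)\|_2^2\lesssim\Theta+\delta^2\eta^2$ on $I$. If $I$ is unbounded, we integrate the equation for the bounded function $a_j^+$ from infinity. By \eqref{dB} and \eqref{dec},
\[
|\cA(\eps(t))-\cA(\eps(t_0))|\lesssim\delta\eta^2+\vartheta_1 .
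\]
Corollary \ref{actcoer} therefore gives
\begin{equation}\label{L2}
\sup_I\|\eps\|_2^2\lesssim\Theta+\delta\eta^2 .
\end{equation}

\textbf{Step 2.} We show that only low frequencies exchange energy with the solitons. For $K\ge10$ let
\[
\Pi=(1-K^{-2}\partial_x^2)^{-1},\qquad L_V=-\partial_x^2-V,\qquad G=\langle L_V\Pi\eps,\Pi\eps\rangle .
\]
The kernel of $\Pi$ is $\frac K2e^{-K|x|}$. Hence, on $L^2$ with any of the weights $e^{\pm\kappa\langle x-y_j\rangle}$, the operators $\Pi$ and $K^{-1}\partial_x\Pi$ are bounded uniformly in $K$.

We write \eqref{eqeps} as
\[
\partial_t\eps=-iL_V\eps+if(\eps)+i\tilde n-i\cE,\qquad |\tilde n|\lesssim\sum_j|R_j|\rho+\vartheta|\eps| .
\]
Then
\[
G'=-\langle(\partial_tV)\Pi\eps,\Pi\eps\rangle+2\langle L_V\Pi\eps,i[\Pi,V]\eps\rangle
+2\langle\Pi L_V\Pi\eps,i(f(\eps)+\tilde n-\cE)\rangle .
\]
Since $1-\Pi=-K^{-2}\partial_x\Pi\partial_x$, \eqref{XZ} shows that the first term is $-\langle(\partial_tV)\eps,\eps\rangle+O(K^{-1}X^2)$. For the second term we use
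\[
[\Pi,V]=K^{-2}\Pi(\partial_x^2V+2\partial_xV\,\partial_x)\Pi .
\]
The coefficients are localized near the points $y_j$, where $\Pi L_V\Pi\eps$ is $O(KX)$ in weighted $L^2$. So the second term is $O(K^{-1}X^2)$.

In the third term, all contributions are $O_K(\delta Z+\vartheta)$ except that of $\langle-\partial_x^2\Pi^2\eps,if(\eps)\rangle$, which is not localized. The operator $-\partial_x^2\Pi^2=K^2(\Pi-\Pi^2)$ is the convolution with a real, even, exponentially decaying function $k$. With $W=|\eps|^{p-1}$, symmetrization gives
\[
\langle k*\eps,iW\eps\rangle=\frac12\iint k(x-x')\big(W(x)-W(x')\big)\im\big(\bar\eps(x)\eps(x')\big)\,dx\,dx' .
\]
We have $|\partial_xW|\lesssim\rho|\partial_x\rho|$ because $p>5$. By H\"older's inequality and \eqref{GN},
\[
|\langle k*\eps,iW\eps\rangle|\lesssim_K\|\partial_xW\|_{4/3}\|\eps\|_8^2
\lesssim\|\eps\|_8^4\|\partial_x\rho\|_2\lesssim\delta^2\|\partial_x\rho\|_2^2 .
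\]
Comparing with \eqref{dH} and using \eqref{dec}, we conclude that
\begin{equation}\label{HG}
\int_I|(H-G)'|\,dt\le(CK^{-1}+C_K\delta)\eta^2+C_K\vartheta_1 .
\end{equation}

\textbf{Step 3.} We have $H-G=\|\partial_x\eps\|_2^2+O_K(\|\eps\|_2^2)$. Hence \eqref{L2} and \eqref{HG} imply
\[
\eta^2\le C_K\Theta+(CK^{-1}+C_K\delta)\eta^2 .
\]
We choose $K$ large and then $\delta_0$ small. As $t_0\in I$ was arbitrary, \eqref{star} follows.
\end{proof}

\section{Proof of asymptotic stability}

\begin{proof}[Proof of Theorem \ref{thm2}]
(1) By \eqref{dec}, $m\in L^1(0,\infty)$. By \eqref{dec} and \eqref{GN}, $\int_0^\infty\|\eps\|_\infty^6dt<\infty$. The function $\eps$ is bounded in $H^1$ and Lipschitz in $H^{-1}$, hence uniformly continuous in $L^\infty$. Therefore $\|\eps(t)\|_\infty\to0$.

If $u(0)\in\cU(\alpha,D)$, then Proposition \ref{key} on $[0,\infty)$ gives $\sup_t\|\eps\|_{H^1}\lesssim\alpha+e^{-cD}$. By \eqref{dec}, the same bound holds for $|\omega_j-\omega_j^0|+|v_j-v_j^0|$. Together with \eqref{small}, this proves the last assertion of (1).

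(2) We use the topological argument of \cite{CMM11}. Let $\beta=\alpha+e^{-cD}$, with $c$ so small that $\vartheta(0)\lesssim\beta^2$. Let $\mu$ be a large constant, and assume that $\beta$ is small depending on $\mu$ and $\delta_0$. For $|b|\le2\mu\beta$ consider the solution with the stated data. Since $a^+_j$ vanishes on $\cN_{\omega_j^0}$, its decomposition satisfies
\[
\|\eps(0)\|_{H^1}\lesssim\mu\beta,\qquad |a^+(0)-b|\le C\beta,
\]
with $C$ independent of $\mu$.

As long as $|a^+|\le\mu\beta$, \eqref{star} and \eqref{dec} keep the solution in $\cU(C\mu\beta,D-2)$. So it can neither blow up nor leave $\cU(\delta_0,D_0)$. Let $T(b)\in[0,\infty]$ be the first time at which $|a^+|\ge\mu\beta$. If $|a^+(T(b))|=\mu\beta$, then \eqref{eqa} gives, at that time,
\[
\tfrac12(|a^+|^2)'\ge(\min_je_j)\mu^2\beta^2-C\mu\beta(\delta_0\mu\beta+\beta)>0
\]
for small $\delta_0$ and large $\mu$.

Suppose that $T(b)<\infty$ for all $b$. By this transversality and the continuity of the flow, $T(b)$ is continuous. Then $b\mapsto a^+(T(b))$ is a continuous map from the ball $|b|\le2\mu\beta$ to $\R^N\setminus\{0\}$. On the boundary $T(b)=0$, and the map is homotopic to the identity in $\R^N\setminus\{0\}$. This is impossible, so $T(b)=\infty$ for some $b$.
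\end{proof}

\section{Proof of classification}

\subsection{Exponential convergence}

Let $u$ be as in Theorem \ref{thm1}. After a time translation, \eqref{hyp} holds with $T=\infty$. By Lemma \ref{mod}, $\|\eps(t)\|_{H^1}\to0$ and $(\omega_j,v_j)\to(\omega_j^0,v_j^0)$. We apply Proposition \ref{key} on $[t,\infty)$, where the infimum is zero, and obtain
\[
\|\eps(t)\|_{H^1}^2\lesssim|a^-(t)|^2+\vartheta(t).
\]
Then \eqref{eqa} yields $(|a^-|^2)'\le-(\min_je_j)|a^-|^2+C\vartheta$. Hence $a^-$, $\eps$ and $m$ decay exponentially. It follows that
\[
\omega_j,\qquad v_j,\qquad y_j-2v_j^0t,\qquad\gamma_j-(\omega_j^0+(v_j^0)^2)t
\]
converge exponentially. This proves the first assertion of Theorem \ref{thm1}.

\subsection{Difference of two multi-solitons}

From now on $R_j(t)=\Gamma_j(t)Q_{\omega_j^0}$ are the limiting solitons, relabeled so that $e_1\le\dots\le e_N$. Constants may depend on the solutions. For a function $z(t)$ we write $a_k[z](t)=a_k^-(\Gamma_k(t)^{-1}z(t))$.

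\begin{lemma}\label{diff}
Let $u$ and $\tilde u$ be solutions that converge exponentially to $\sum_kR_k$ in $H^1$, and let $z=u-\tilde u$. Let $0\le j\le N$, and assume that $a_k[z]=o(e^{-e_kt})$ for all $k\le j$. If $j=N$, then $z=0$. If $j<N$, then $e^{e_{j+1}t}a_{j+1}[z]$ has a finite limit as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $z_k=\Gamma_k^{-1}z$, $a=(a_k[z])_k$ and $\bar z(t)=\sup_{\tau\ge t}\|z(\tau)\|_2$. We have the pointwise equation
\[
i\partial_tz+\partial_x^2z+\sum_kf'(R_k)z=O(e^{-ct}|z|).
\]
Hence $\|\partial_tz_k-\cL_kz_k\|_0\lesssim e^{-ct}\|z\|_2$. By \eqref{B1} and \eqref{B3}, $\frac d{dt}\cA(z)=O(e^{-ct}\|z\|_2^2)$.

We integrate from infinity this equation and the equations for $P_{0,k}z_k$ and $a_k^+(z_k)$. Here we use that $z$ decays exponentially and that $\cL_k^2=0$ on $\cN_{\omega_k^0}$. The result is
\[
|\cA(z(t))|\lesssim e^{-ct}\bar z(t)^2,\qquad
\|P_{0,k}z_k(t)\|_2+|a_k^+(z_k(t))|\lesssim e^{-ct}\bar z(t).
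\]
Integrating forward the equation for $a$ gives $\sup_{\tau\ge t}|a(\tau)|\lesssim|a(t)|+e^{-ct}\bar z(t)$. By Corollary \ref{actcoer}, we get $\bar z(t)\lesssim|a(t)|$ for large $t$. Thus $a$ satisfies the closed system
\begin{equation}\label{ode}
a_k'=-e_ka_k+O(e^{-ct}|a|).
\end{equation}

Suppose that $|a|\lesssim e^{-\beta t}$ for some $\beta\ge0$, and choose $\beta'\in(\beta+c/2,\beta+c)$ different from every $e_k$. If $e_k>\beta'$, forward integration of \eqref{ode} gives $|a_k|\lesssim e^{-\beta't}$. If $e_k<\beta'$, then $e^{e_kt}a_k$ has a limit $l_k$, and
\[
a_k=l_ke^{-e_kt}+O(e^{-\beta't}).
\]
By assumption $l_k=0$ for $k\le j$. So $\beta$ can be replaced by $\min(\beta',e_{j+1})$, where $e_{N+1}:=\infty$.

If $j<N$, finitely many steps give $|a|\lesssim e^{-e_{j+1}t}$, and the limit exists by \eqref{ode}. If $j=N$, then $a$ decays faster than any exponential. Since $|a'|\lesssim|a|$, it vanishes for large $t$, and so does $z$.
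\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm1}]
We choose the parameters one at a time, as in \cite{Com11}. Suppose that $j<N$ and that $A_1,\dots,A_j$ satisfy
\begin{equation}\label{ind}
a_k[u-\Phi_{A_1,\dots,A_j}]=o(e^{-e_kt})\qquad(k\le j).
\end{equation}
This is vacuous for $j=0$. By Lemma \ref{diff} we may define
\[
A_{j+1}:=\lim_{t\to\infty}e^{e_{j+1}t}a_{j+1}[u-\Phi_{A_1,\dots,A_j}].
\]
We have $a_{j+1}[\Gamma_{j+1}Y^-_{\omega^0_{j+1}}]=1$. For $k\le j$ we have $a_k[\Gamma_{j+1}Y^-_{\omega^0_{j+1}}]\to0$ and $e_k\le e_{j+1}$. So \eqref{combet} gives \eqref{ind} with $j+1$ in place of $j$. When $j=N$, Lemma \ref{diff} yields $u=\Phi_A$. The vector $A$ is unique because the $\Phi_A$ are pairwise distinct.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The two solitons $R(t,x)$ and $-R(t,-x)$ have the same frequency, so $e_1=e_2$. Let $\Phi$ be the solution with no parameter in \eqref{combet}. Then
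\[
A=\lim_{t\to\infty}e^{e_1t}\big(a_1[\Phi_A-\Phi],a_2[\Phi_A-\Phi]\big).
\]
By Theorem \ref{thm1}, the symmetry $u\mapsto-u(t,-x)$ maps the family $(\Phi_A)$ to itself. It exchanges $a_1[\cdot]$ and $a_2[\cdot]$, because $Y^\pm$ are even. It therefore acts on $A$ as an affine involution with linear part $(A_1,A_2)\mapsto(A_2,A_1)$. The fixed points of such a map form a line, and they correspond to the odd solutions.
\end{proof}

\end{document}
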